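\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\maj}{maj}

\begin{document}

\title{The Sharp $A_2$ Exponent of the Walsh--Carleson Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-weight estimate of mixed $A_2$--$A_\infty$ type for the maximal partial sum operator of Walsh--Fourier series, and show that the optimal power of the $A_2$-characteristic in its one-weight norm is $3/2$. Up to a logarithm, its $L^p$ norm grows like $(p-1)^{-3/2}$ as $p\to1$, where the classical bound is $(p-1)^{-2}$. A variant of the example that proves sharpness gives everywhere divergent Walsh--Fourier series in $L(\log L)^a$ for all $a<3/4$; the previous exponent was $1/2$.
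\end{abstract}

\maketitle

\section{Introduction}

We determine the sharp weighted exponent of the \emph{Walsh--Carleson operator}
\begin{equation*}
 Wf=\sup_{n\ge0}\abs{S_nf},\qquad S_nf=\sum_{j<n}\Big(\int_0^1fw_j\Big)w_j,
\end{equation*}
where $(w_j)$ is the Walsh--Paley system on $[0,1)$. By the work of Di~Plinio and Lerner \cite{DP14,DPL14}, this operator satisfies sparse bounds
\begin{equation}\label{eq:sparse}
 \int_0^1 \abs g\,Wf\lesssim s'\sum_{Q\in\cS}\av{\abs f^s}_Q^{1/s}\av{\abs g}_Q\abs Q,\qquad 1<s\le2 .
\end{equation}
The weighted theory of the right hand side is well understood; see \cite{HP13,FH18} and, for recent developments, \cite{GL26}. As explained by Fackler and Hyt\"onen \cite{FH18} in the case of rough singular integrals, one takes $s'$ comparable to an $A_\infty$-characteristic, and \eqref{eq:sparse} gives $\norm W_{L^2_\omega\to L^2_\omega}\lesssim[\omega]_{A_2}^2$. The question is whether the true bound is this quadratic one, or linear as for Calder\'on--Zygmund operators \cite{Hyt12}. It is neither.

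All characteristics below are dyadic. Our first result is a two-weight estimate.

\begin{theorem}\label{thm:main}
Let $\omega,\sigma\in A_\infty$ and $\Lambda=[\omega]_{A_\infty}+[\sigma]_{A_\infty}$. Then $W(\cdot\,\sigma)$ is bounded from $L^2_\sigma$ to $L^2_\omega$ exactly when $[\omega,\sigma]_{A_2}=\sup_I\av\omega_I\av\sigma_I$ is finite, and
\begin{equation*}
 [\omega,\sigma]_{A_2}^{1/2}\le\norm{W(\cdot\,\sigma)}_{L^2_\sigma\to L^2_\omega}\lesssim[\omega,\sigma]_{A_2}^{1/2}\,\Lambda\log\Lambda .
\end{equation*}
\end{theorem}

The first inequality is immediate, since $W(\one_I\sigma)\ge\av\sigma_I$ on $I$. For one weight the second inequality gives $[\omega]_{A_2}^{3/2}$ up to a logarithm, and this power is optimal.

\begin{theorem}\label{thm:sharp}
Let $1<p\le2$.
\begin{enumerate}
\item[(a)] For $t\ge2$ one has
\begin{equation*}
 t^{\frac3{2(p-1)}}\lesssim_p\sup_{[\omega]_{A_p}\le t}\norm W_{L^p_\omega\to L^p_\omega}\lesssim_p t^{\frac3{2(p-1)}}\log t .
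\end{equation*}
\item[(b)] With absolute constants, $(p')^{3/2}\lesssim\norm W_{L^p\to L^p}\lesssim(p')^{3/2}\log p'$.
\item[(c)] $W$ is bounded from $L(\log L)^a$ to $L^1$ if $a>3/2$, and unbounded if $a<3/2$.
\end{enumerate}
\end{theorem}

The construction behind the lower bounds also advances Kolmogorov's divergence problem for the Walsh system.

\begin{theorem}\label{thm:div}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be nondecreasing, with $\varphi(t)=o(t(\log t)^{3/4})$ as $t\to\infty$. Then there is $f\in L^1$ such that $\int_0^1\varphi(\abs f)<\infty$ and $\sup_n\abs{S_nf(x)}=\infty$ for every $x\in[0,1)$.
\end{theorem}

These statements compare as follows with the best earlier results known to us.

\begin{itemize}
\item In Theorem~\ref{thm:sharp}(a), the upper exponent was $2/(p-1)$ \cite{DPL14}. The lower exponent was $1/(p-1)$, which is already forced by the dyadic maximal function.

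\item The $L^p$ boundedness of $W$ is due to Billard \cite{Bil67} and Sj\"olin \cite{Sjo69}. As in Hunt's theorem for trigonometric series \cite{Hun68}, the classical estimates are $O((p')^2)$ in (b) and $a\ge2$ in (c). The exponent $2$ is thus not optimal for Walsh series. On the other hand, $W$ does not map $L\log L$ to $L^1$.

\item Bochkarev \cite{Boc04} proved Theorem~\ref{thm:div} with $(\log t)^{1/2}$ in place of $(\log t)^{3/4}$. Konyagin's trigonometric example \cite{Kon00} has $(\log t/\log\log t)^{1/2}$. In the other direction, Walsh--Fourier series converge almost everywhere in $L\log L\log\log\log L$ \cite{SS03}.

\item Theorem~\ref{thm:main} cannot be reached by improving the factor $s'$ in \eqref{eq:sparse} and arguing as before. By Remark~\ref{rem:sparse} this factor must be at least of order $(s')^{3/4}$, so that argument stops at the exponent $7/4$.
\end{itemize}

Several questions stay open. We do not know whether the logarithms in Theorems~\ref{thm:main} and~\ref{thm:sharp} are needed, or whether $3/4$ is optimal in Theorem~\ref{thm:div}. We claim nothing for the trigonometric system; our examples use a feature of Walsh partial sums that has no evident counterpart there.

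The point of the upper bound is that the factor $s'$ in \eqref{eq:sparse} need not be paid anew on every sparse interval. We split it into a part that uses up entropy of $f$ and a part that uses up entropy of the frequencies at which the supremum in $Wf$ is attained. Each part is then summed over all scales at once.

Several tools are borrowed. We work in the Walsh phase plane (see \cite{Thi00}), with Bellman functions in the manner of \cite{NTV99} in place of tree estimates. Lemma~\ref{lem:chang} is a martingale version of the entropy proof \cite{IMR14} of Chang's lemma \cite{Cha02}. The concluding use of the Cauchy--Schwarz inequality is modelled on \cite{PP02}. Concentrating a function on a set where many Walsh functions are constant is a classical device in divergence examples \cite{SWS90,Boc04}. The addresses in Section~\ref{sec:div} were suggested by the hashed equality tests used for the comparison function in \cite{AW17}.

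After the preliminaries, Section~\ref{sec:dom} dominates $W$ by a sparse form and two sequences, which are estimated in Section~\ref{sec:pack}. The last two sections contain the examples.

\section{Preliminaries}

Let $\cD_k$ be the set of dyadic subintervals of $[0,1)$ of length $2^{-k}$. Let $E_k$ be the corresponding conditional expectation, and $\Delta_k=E_k-E_{k-1}$. All intervals are dyadic and all functions are real. We write $\av f_I$ for the average over $I$, $\av f_{s,I}=\av{\abs f^s}_I^{1/s}$, and $\av f_I^\sigma=\av{f\sigma}_I/\av\sigma_I$.

If $x_1,x_2,\dots$ are the binary digits of $x$ and $n=\sum_{k\ge1}n_k2^{k-1}$ with $n_k\in\{0,1\}$, then $r_k(x)=(-1)^{x_k}$ and $w_n=\prod_kr_k^{n_k}$. Thus $w_mw_n=w_{m\oplus n}$, where $\oplus$ is digitwise addition modulo $2$. Let $n^{(k)}$ be obtained from $n$ by replacing $n_1,\dots,n_k$ by zeros. An integer $j$ satisfies $n^{(k)}\le j<n$ exactly when the highest digit in which $j$ and $n$ differ has an index $i\le k$ with $n_i=1$. This gives \emph{Paley's formula}
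\begin{equation}\label{eq:paley}
 S_nf-S_{n^{(k)}}f=w_n\sum_{i=1}^kn_i\Delta_i(w_nf).
\end{equation}

We use \emph{Pinsker's inequality}: if $u,v>0$ have the same mean $F$ on a probability space, then
\begin{equation}\label{eq:pinsker}
 \mathbb E\,u\log\frac uv\ge\frac{(\mathbb E\abs{u-v})^2}{2F}.
\end{equation}
For $f>0$ and $s>1$, Jensen's inequality for the measure $f\,dx/\int_Rf$ gives
\begin{equation}\label{eq:ent}
 \Ent_R(f):=\int_Rf\log\frac f{\av f_R}\le s'\abs R\av f_R\log\frac{\av f_{s,R}}{\av f_R}\le s'\abs R\av f_{s,R}.
\end{equation}

A \emph{weight} is an integrable function that is positive almost everywhere. With $M$ the dyadic maximal operator, put
\begin{equation*}
 [\omega]_{A_p}=\sup_I\av\omega_I\av{\omega^{1-p'}}_I^{p-1},\qquad[\sigma]_{A_\infty}=\sup_I\frac1{\sigma(I)}\int_IM(\sigma\one_I).
\end{equation*}
One has $1\le[\omega]_{A_\infty}\lesssim[\omega]_{A_2}$ \cite{HP13}. A family $\cS$ of intervals is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\cS$, with $\abs{E_Q}\ge\abs Q/2$. In this case
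\begin{equation}\label{eq:sparsepack}
 \sum_{Q\in\cS,\,Q\subset R}\sigma(Q)\le2\int_RM(\sigma\one_R)\le2[\sigma]_{A_\infty}\sigma(R).
\end{equation}
The operator $\cM_\sigma f=\sup_I\one_I(\av{\abs f^{3/2}}_I^\sigma)^{2/3}$ is bounded on $L^2_\sigma$ with an absolute constant, by Doob's inequality.

\begin{lemma}\label{lem:rh}
There is an absolute constant $C_0\ge6$ such that $s'\ge C_0[\sigma]_{A_\infty}$ implies $\av{f\sigma}_{s,I}\le2\av\sigma_I\inf_I\cM_\sigma f$ for all $f$ and $I$.
\end{lemma}

\begin{proof}
By the sharp reverse H\"older inequality \cite{HP13,HPR12}, whose proof is dyadic, $\av{\sigma^u}_I\le2\av\sigma_I^u$ for $1\le u\le1+c/[\sigma]_{A_\infty}$, where $c>0$ is absolute. If $C_0$ is large, this applies to $u=s/(3-2s)$. H\"older's inequality then gives
\begin{equation*}
 \av{f\sigma}_{s,I}\le\av{\abs f^{3/2}\sigma}_I^{2/3}\av{\sigma^u}_I^{1/(3u)}\le2\av\sigma_I\big(\av{\abs f^{3/2}}_I^\sigma\big)^{2/3}.\qedhere
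\end{equation*}
\end{proof}

\begin{lemma}\label{lem:embed}
Let $A_I\ge0$ satisfy $\sum_{I\subset R}A_I\le\int_R\Phi\,\sigma$ for all $R$, where $\Phi\ge0$. If $0\le\lambda_I\le\inf_I\Psi$ for all $I$, then $\sum_IA_I\lambda_I\le\int\Phi\Psi\,\sigma$.
\end{lemma}

\begin{proof}
Apply the hypothesis to the maximal intervals with $\lambda_I>t$. This gives $\sum_{\lambda_I>t}A_I\le\int_{\{\Psi>t\}}\Phi\,\sigma$. Now integrate over $t>0$.
\end{proof}

\section{Domination by a Sparse Form and Two Sequences}\label{sec:dom}

We fix $L\ge1$, an even integer $q\ge6$, the exponent $s=q'$, and strictly positive functions $f,g$ that are constant on the intervals of $\cD_L$. Let
\begin{equation*}
 W_Lf=\max_{n<2^L}\abs{S_nf},\qquad \cI=\bigcup_{k<L}\cD_k,\qquad F_I=\av f_I,\qquad G_I=\av g_I .
\end{equation*}
The set $\Gamma_k=\{\theta<2^L:\theta=\theta^{(k)}\}$ is a vector space over $\mathbb F_2$ under $\oplus$. For $I\in\cD_k$, the functions $w_\theta$ with $\theta\in\Gamma_k$ are the characters of $I$ at resolution $2^{-L}$, and we put $\hat f_I(\theta)=\av{fw_\theta}_I$. If $k<L$, we write $r_I=r_{k+1}$ and $\theta^*=\theta\oplus2^k$, and $I_\pm$ is the half of $I$ on which $r_I=\pm1$. Then
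\begin{equation}\label{eq:halves}
 \av{fw_\theta}_{I_\pm}=\hat f_I(\theta)\pm\hat f_I(\theta^*).
\end{equation}

Choose $n(x)<2^L$ and $\varsigma(x)=\pm1$, constant on the intervals of $\cD_L$, such that $W_Lf(x)=\varsigma(x)S_{n(x)}f(x)$. The \emph{state} of $x$ at time $k\le L$ is the triple
\begin{equation*}
 z=(I,\theta,\kappa),\qquad x\in I\in\cD_k,\quad\theta=n(x)^{(k)},\quad\kappa=\varsigma(x)w_\theta(x).
\end{equation*}
We write $I=I_z$, and $E_z\subset I$ is the set of points that have this state. Only states with $E_z\ne\emptyset$ are considered. Define
\begin{equation*}
 a_z=\kappa\hat f_I(\theta),\qquad \nu_z=\av{g\one_{E_z}}_I,
\end{equation*}
and, if $I\in\cI$,
\begin{gather*}
 b_z=\kappa\hat f_I(\theta^*),\qquad \delta_z=\av{g\one_{E_z}r_I}_I,\\
 m_z=\min(\abs{a_z},\abs{b_z}),\qquad\bar m_z=\max(\abs{a_z},\abs{b_z}).
\end{gather*}
Note that $\abs{\delta_z}\le\nu_z$ and $\sum_{I_z=I}\nu_z=G_I$. The two sequences in the title of this section are, for $I\in\cI$,
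\begin{align*}
 \beta_I&=\max\big\{\min(\abs{\hat f_I(\theta)},\abs{\hat f_I(\theta^*)}):\abs{\hat f_I(\theta)}\ge q^{-2}F_I\big\},\\
 h_I&=\sum\big\{\abs{\delta_z}:I_z=I,\ \nu_z\ge q^{-4q}G_I\big\}.
\end{align*}

\begin{proposition}\label{prop:dom}
There is a sparse family $\cS$ of intervals of length at least $2^{-L}$ such that, with an absolute constant,
\begin{equation*}
 \int gW_Lf\lesssim\sum_{Q\in\cS}\av f_{s,Q}\av g_Q\abs Q+\sum_{I\in\cI}\abs I\beta_Ih_I .
\end{equation*}
\end{proposition}

We first describe how states evolve. Put
\begin{equation*}
 X_k(x)=\varsigma(x)w_{n(x)}(x)E_k(w_{n(x)}f)(x).
\end{equation*}
Let $z=(I,\theta,\kappa)$ be a state at time $k<L$. For $x\in E_z$, the function $w_{n(x)}w_\theta$ is constant on $I$. Hence \eqref{eq:halves} shows that
\begin{equation}\label{eq:X}
 X_k=a_z,\qquad X_{k+1}=a_z+r_Ib_z\qquad\text{on }E_z .
\end{equation}
To pass to time $k+1$, one sets the digit $\theta_{k+1}$ to zero and multiplies $\kappa$ by $r_I(x)^{\theta_{k+1}}$. So all points of $E_z\cap I_\pm$ have the same next state $z_\pm$. It satisfies $a_{z_\pm}=a_z\pm b_z$, and $\av{g\one_{E_z}}_{I_\pm}=\nu_z\pm\delta_z$. Different states may have the same successor.

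For a function $\cB$ on intervals let
\begin{equation*}
 \partial\cB(I)=\tfrac12\big(\cB(I_+)+\cB(I_-)\big)-\cB(I).
\end{equation*}
A \emph{tree} with top $Q$ is a set $\mathcal T\subset\cI$ of subintervals of $Q$ that contains $Q$ and, with each member $I$, all intervals between $I$ and $Q$. The halves of members of $\mathcal T$ that do not belong to $\mathcal T$ are its \emph{ends}. They partition $Q$, and
\begin{equation}\label{eq:tel}
 \sum_{I\in\mathcal T}\abs I\,\partial\cB(I)=\sum_{J\text{ end}}\abs J\cB(J)-\abs Q\cB(Q).
\end{equation}

\begin{lemma}\label{lem:merge}
Let $B_I(a,\nu)\ge0$ be superadditive in $\nu\ge0$, with $B_I(a,0)=0$. Put $\cB(I)=\sum_{I_z=I}B_I(a_z,\nu_z)$ and, for $I_z=I\in\cI$,
\begin{equation*}
 \partial B(z)=\frac12\sum_\pm B_{I_\pm}(a_z\pm b_z,\nu_z\pm\delta_z)-B_I(a_z,\nu_z).
\end{equation*}
Then $\sum_{I_z=I}\partial B(z)\le\partial\cB(I)$.
\end{lemma}

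\begin{proof}
Let $z'$ be a state with $I_{z'}=I_\pm$. Then $\nu_{z'}$ is the sum of $\nu_z\pm\delta_z$ over the states $z$ with $z_\pm=z'$, and all of these have $a_z\pm b_z=a_{z'}$. Apply superadditivity.
\end{proof}

In the next lemma the minimum $m_z$ takes the place of $\abs{b_z}$. This is essential for Section~\ref{sec:pack}.

\begin{lemma}\label{lem:min}
One has $\int gW_Lf\le\int fg+2\sum_{I_z\in\cI}\abs{I_z}\abs{\delta_z}m_z$.
\end{lemma}

\begin{proof}
By \eqref{eq:paley}, $W_Lf(x)=\sum_{k<L}n_{k+1}(x)(X_{k+1}(x)-X_k(x))$. The digit $n_{k+1}(x)$ is determined by the state of $x$ at time $k$. So \eqref{eq:X} gives
\begin{equation*}
 \int gW_Lf\le\sum_{I_z\in\cI}\abs{I_z}\abs{b_z}\abs{\delta_z}.
\end{equation*}
Take $B(a,\nu)=\nu\abs a$, and omit the index $z$. Since
\begin{equation}\label{eq:minmax}
 \abs{a+b}+\abs{a-b}=2\bar m,\qquad\big\lvert\abs{a+b}-\abs{a-b}\big\rvert=2m,
\end{equation}
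and $\bar m-\abs a=\abs b-m$, we have $\partial B\ge\nu(\abs b-m)-\abs\delta m$. Therefore
\begin{equation*}
 \abs\delta\abs b\le\nu(\abs b-m)+\abs\delta m\le\partial B+2\abs\delta m .
\end{equation*}
Finally $\sum_z\abs{I_z}\partial B(z)\le\int g\abs{X_L}=\int fg$, by Lemma~\ref{lem:merge} and \eqref{eq:tel}.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $\mathcal T$ be a tree with top $Q$, and suppose that $\av f_{s,I}\le1$ and $\av g_I\le1$ for all its members and ends. Then
\begin{equation*}
 \cX:=\sum_{I_z\in\mathcal T}\abs{I_z}\abs{\delta_z}m_z\lesssim\abs Q+\sum_{I\in\mathcal T}\abs I\beta_Ih_I .
\end{equation*}
\end{lemma}

\begin{proof}
All sums over $z$ run over $I_z\in\mathcal T$. We have $\bar m_z\le1$ and $\nu_z\le1$. We begin with two inequalities.

For $0<\gamma\le\frac12$ take $B=\nu^{1+\gamma}$. Its second derivative is at least $\gamma\nu^{\gamma-1}/2$ on $(0,2\nu]$, so $\partial B\ge\gamma\nu^{\gamma-1}\delta^2/4$. Since $\cB\le1$ on the ends, Lemma~\ref{lem:merge} and \eqref{eq:tel} give
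\begin{equation}\label{eq:power}
 \sum_z\abs{I_z}\nu_z^{\gamma-1}\delta_z^2\le\frac4\gamma\abs Q .
\end{equation}

Next let $U(I)=\sum_\theta\hat f_I(\theta)^q$. By the Hausdorff--Young inequality, $U\le1$ on the ends. As $q$ is even and at least $4$, the binomial theorem gives
\begin{equation*}
 \tfrac12\big((a+b)^q+(a-b)^q\big)\ge a^q+b^q+\max(\abs a,\abs b)^{q-2}\min(\abs a,\abs b)^2 .
\end{equation*}
We apply this to each pair $\{\theta,\theta^*\}$, using \eqref{eq:halves}. A pair belongs to at most four states with a given interval. Hence \eqref{eq:tel} for $U$ yields
\begin{equation}\label{eq:HY}
 \sum_z\abs{I_z}\bar m_z^{q-2}m_z^2\le4\abs Q .
\end{equation}

Now set $\gamma=1/(4q)$ and $\tau(\nu)=q^{-1}\nu^\gamma$. We split $\cX=\cX_1+\cX_2+\cX_3$ according to three cases.

\textbf{Case 1:} $\bar m_z>\tau(\nu_z)$ and $\nu_z>q^{-4q}$. Then $\bar m_z>q^{-2}\ge q^{-2}F_{I_z}$ and $\nu_z>q^{-4q}G_{I_z}$. Hence $\cX_1\le\sum_{I\in\mathcal T}\abs I\beta_Ih_I$.

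\textbf{Case 2:} $\bar m_z>\tau(\nu_z)$ and $\nu_z\le q^{-4q}$. Then $\bar m_z^{q-2}\ge q^{-q}\nu_z^{1/4}\ge\nu_z^{1/2}$, so that
\begin{equation*}
 \abs{\delta_z}m_z\le\nu_z^{1/2}m_z^2+\nu_z^{-1/2}\delta_z^2\le\bar m_z^{q-2}m_z^2+\nu_z^{-1/2}\delta_z^2 .
\end{equation*}
By \eqref{eq:HY}, and \eqref{eq:power} with exponent $\frac12$, we get $\cX_2\le12\abs Q$.

\textbf{Case 3:} $\bar m_z\le\tau(\nu_z)$. We use $B(a,\nu)=\nu(a^2+\tau(\nu)^2)^{1/2}$. It is superadditive because $B/\nu$ increases with $\nu$, and $\cB\le2$ on the ends.

Consider a state belonging to any of the three cases, and write $\tau=\tau(\nu)$ and $\phi(t)=(t^2+\tau^2)^{1/2}$. The function $(t^2+y^2)^{1/2}$ is convex in $y$, and $u^{1+\gamma}-u\ge\gamma(u-1)$ for $u\ge0$. So for every $\nu'\ge0$,
\begin{equation*}
 B(t,\nu')\ge\nu'\phi(t)+\nu'\big(\tau(\nu')-\tau\big)\frac\tau{\phi(t)}\ge\nu'\phi(t)+\gamma(\nu'-\nu)\frac{\tau^2}{\phi(t)} .
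\end{equation*}
Both $\phi$ and $\tau^2/\phi$ are even and $1$-Lipschitz. With \eqref{eq:minmax} it follows that
\begin{equation*}
 \partial B\ge\nu\Big(\frac{\phi(a+b)+\phi(a-b)}2-\phi(a)\Big)-2\abs\delta m .
\end{equation*}
The bracket is nonnegative. In Case 3 it is at least $b^2/(24\tau)$, since $\phi''\ge1/(12\tau)$ on $[-2\tau,2\tau]$. Summing over all states, we obtain from Lemma~\ref{lem:merge} and \eqref{eq:tel} that
\begin{equation*}
 \sum_{\text{Case 3}}\abs{I_z}\frac{\nu_zb_z^2}{\tau(\nu_z)}\le48\big(\abs Q+\cX\big).
\end{equation*}
By \eqref{eq:power} we also have $\sum_z\abs{I_z}\tau(\nu_z)\delta_z^2/\nu_z\le16\abs Q$. Since
\begin{equation*}
 \abs\delta m\le\abs\delta\abs b\le\frac1{96}\frac{\nu b^2}\tau+24\frac{\tau\delta^2}\nu ,
\end{equation*}
we conclude that $\cX_3\le\frac12\cX+385\abs Q$. We add the three cases and absorb the finite quantity $\frac12\cX$.
\end{proof}

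\begin{proof}[Proof of Proposition~\ref{prop:dom}]
Put $[0,1)$ into $\cS$. Given $Q\in\cS$, add the maximal intervals $I\subset Q$ with $\av{f^s}_I>4\av{f^s}_Q$ or $\av g_I>4\av g_Q$. They have length at least $2^{-L}$ and total length at most $\abs Q/2$, so $\cS$ is sparse. Off these intervals we have $fg\le16\av f_{s,Q}\av g_Q$ on $Q$. Hence $\int fg$ is bounded by a multiple of the sparse form.

For $Q\in\cS\cap\cI$, the intervals of $\cI$ whose smallest ancestor in $\cS$ is $Q$ form a tree, and these trees partition $\cI$. On the members and ends of the tree of $Q$ we have $\av f_{s,I}\le8\av f_{s,Q}$ and $\av g_I\le8\av g_Q$. The quantities $\abs{\delta_z}m_z$ and $\beta_Ih_I$ are homogeneous of degree one in each of $f$ and $g$. So we may apply Lemma~\ref{lem:tree} to each tree after normalizing, and Lemma~\ref{lem:min} finishes the proof.
\end{proof}

\section{Packing Estimates for the Two Sequences}\label{sec:pack}

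We keep the notation of the previous section. The sums in the next result run over all scales, and no stopping condition is imposed on them.

\begin{proposition}\label{prop:pack}
For every $R\in\cI$, with sums over $I\in\cI$,
\begin{equation*}
 \sum_{I\subset R}\abs I\frac{\beta_I^2}{F_I}\lesssim q\log q\,\abs R\av f_{s,R},\qquad
 \sum_{I\subset R}\abs I\frac{h_I^2}{G_I}\lesssim q\log q\,\abs R\av g_{s,R}.
\end{equation*}
\end{proposition}

The first estimate rests on the following lemma, which is the main step of the paper. For $0<\rho\le1$ let $\beta_{I,\rho}$ be the largest value of $\abs{\hat f_I(\theta^*)}$ over those $\theta$ for which
\begin{equation}\label{eq:level}
 \abs{\hat f_I(\theta^*)}\le\abs{\hat f_I(\theta)},\qquad\rho F_I\le\abs{\hat f_I(\theta)}\le2\rho F_I .
\end{equation}
If there is no such $\theta$, let $\beta_{I,\rho}=0$.

\begin{lemma}\label{lem:chang}
For all $\rho$ and $R$ one has $\sum_{I\subset R}\abs I\beta_{I,\rho}^2/F_I\le8\Ent_R(f)$.
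\end{lemma}

\begin{proof}
For $I\in\cD_k$ and a subspace $V\subset\Gamma_k$, let $f_V=\sum_{\theta\in V}\hat f_I(\theta)w_\theta$. On $I$ this is the conditional expectation of $f$ with respect to the functions $w_\theta$, $\theta\in V$. In particular $f_V>0$. Put
\begin{equation*}
 \cE_I(V)=\av{f_V\log f_V}_I .
\end{equation*}
If $V\subset V'$, then $\cE_I(V')-\cE_I(V)=\av{f_{V'}\log(f_{V'}/f_V)}_I\ge0$. If moreover $\theta\in V'\setminus V$, then $\av{(f_{V'}-f_V)w_\theta}_I=\hat f_I(\theta)$, and \eqref{eq:pinsker} gives
\begin{equation}\label{eq:gain}
 \cE_I(V')-\cE_I(V)\ge\frac{\hat f_I(\theta)^2}{2F_I}.
\end{equation}

We assign a subspace $V_I$ to each interval $I\subset R$ of length at least $2^{-L}$, starting with $V_R=\{0\}$. Suppose that $V_I\subset\Gamma_k$ is given, where $I\in\cD_k$ and $k<L$. Choose $\theta$ that satisfies \eqref{eq:level} and attains $\beta_{I,\rho}$, or $\theta=0$ if there is none. Define
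\begin{equation*}
 V'=\operatorname{span}(V_I,\theta),\qquad V''=\operatorname{span}(V',2^k),\qquad V_{I_+}=V_{I_-}=V''\cap\Gamma_{k+1}.
\end{equation*}
Let $t_I=\dim V'-\dim V_I$ and $u_I=\dim V''-\dim V'$; both are $0$ or $1$. Let
\begin{equation*}
 e_I=\cE_I(V')-\cE_I(V_I),\qquad e_I'=\cE_I(V'')-\cE_I(V').
\end{equation*}

Since $2^k\in V''$, the function $f_{V''}$ agrees on $I_\pm$ with the conditional expectation associated with $V_{I_\pm}$. So $\cE_I(V'')$ is the mean of the two numbers $\cE_{I_\pm}(V_{I_\pm})$. We have $\cE_R(V_R)=F_R\log F_R$, and $\cE_J(V_J)=\av{f\log f}_J$ for $J\in\cD_L$. Hence \eqref{eq:tel} gives
\begin{equation}\label{eq:budget}
 \sum_{I\subset R}\abs I(e_I+e_I')=\Ent_R(f).
\end{equation}

Next, $\dim V_{I_\pm}-\dim V_I=t_I+u_I-1$. The dimension is zero for $I=R$, and also for $I\in\cD_L$ because $\Gamma_L=\{0\}$. So for each $x\in R$ the sum of $t_I+u_I-1$ over $x\in I\subset R$ vanishes. Integrating against $f$, we find
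\begin{equation}\label{eq:count}
 \sum_{I\subset R}\abs IF_I(1-u_I)=\sum_{I\subset R}\abs IF_It_I .
\end{equation}

If $t_I=1$, then $e_I\ge\rho^2F_I/2$ by \eqref{eq:gain} and \eqref{eq:level}. If $u_I=1$, then $\theta^*\in V''\setminus V'$, and \eqref{eq:gain} gives $\beta_{I,\rho}^2/F_I\le2e_I'$. If $u_I=0$, we only use that $\beta_{I,\rho}\le2\rho F_I$. Together with \eqref{eq:count} this shows
\begin{equation*}
 \sum_{I\subset R}\abs I\frac{\beta_{I,\rho}^2}{F_I}\le\sum_{I\subset R}\abs I\big(2e_I'+4\rho^2F_I(1-u_I)\big)\le\sum_{I\subset R}\abs I(2e_I'+8e_I),
\end{equation*}
and we conclude by \eqref{eq:budget}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pack}]
\textbf{Part I.} Since $\abs{\hat f_I(\theta)}\le F_I$, the number $\beta_I$ is at most the maximum of $\beta_{I,\rho}$ over $\rho=2^{-j}$, $1\le j\le\lceil2\log_2q\rceil$. So the first estimate follows from Lemma~\ref{lem:chang} and \eqref{eq:ent}.

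\textbf{Part II.} Put $\eta=q^{-4q}$ and
\begin{equation*}
 B_I(\nu)=(\nu+\eta G_I)\log\Big(1+\frac\nu{\eta G_I}\Big).
\end{equation*}
This function is convex and vanishes at $0$, so it is superadditive. An interval $J\in\cD_L$ carries a single state, and therefore $\cB(J)=B_J(G_J)\lesssim G_J\,q\log q$. By Lemma~\ref{lem:merge} and \eqref{eq:tel},
\begin{equation}\label{eq:Hbudget}
 \sum_{I_z\subset R}\abs{I_z}\partial B(z)\lesssim q\log q\int_Rg .
\end{equation}

Fix a state with interval $I$ and write $G_{I_\pm}=G_I(1\pm v_I)$. Let $\mu=\nu+\eta G_I$ and $u=(\delta+\eta G_Iv_I)/\mu$, so that $\nu\pm\delta+\eta G_{I_\pm}=\mu(1\pm u)$. By \eqref{eq:pinsker} on a two-point space,
\begin{equation*}
 \partial B=\frac\mu2\sum_\pm(1\pm u)\log\frac{1\pm u}{1\pm v_I}\ge\frac\mu2(u-v_I)^2=\frac{(\delta-\nu v_I)^2}{2\mu}.
\end{equation*}
In particular $\partial B\ge0$. If $\nu\ge\eta G_I$, then $\mu\le2\nu$, and so $\delta^2/\nu\le8\,\partial B+2\nu v_I^2$. The Cauchy--Schwarz inequality now gives
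\begin{equation*}
 \frac{h_I^2}{G_I}\le\sum_{I_z=I,\ \nu_z\ge\eta G_I}\frac{\delta_z^2}{\nu_z}\le8\sum_{I_z=I}\partial B(z)+2G_Iv_I^2 .
\end{equation*}
Again by \eqref{eq:pinsker}, $G_Iv_I^2\le2\,\partial(G\log G)(I)$. Hence $\sum_{I\subset R}\abs IG_Iv_I^2\le2\Ent_R(g)$. The second estimate follows from \eqref{eq:Hbudget} and \eqref{eq:ent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By sublinearity, duality and monotone convergence it suffices to bound $\int g\omega\,W_L(f\sigma)$, uniformly in $L$, for strictly positive $f$ and $g$ with $\norm f_{L^2_\sigma}=\norm g_{L^2_\omega}=1$. This integral is unchanged if $f\sigma$ and $g\omega$ are replaced by $E_L(f\sigma)$ and $E_L(g\omega)$. We apply Propositions~\ref{prop:dom} and~\ref{prop:pack} to these two functions, with $q$ the smallest even integer above $C_0\Lambda$. Note that $E_L$ does not increase the $L^s$ averages that occur.

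By Lemma~\ref{lem:rh} and the Cauchy--Schwarz inequality, the sparse form is at most
\begin{equation*}
 2[\omega,\sigma]_{A_2}^{1/2}\Big(\sum_{Q\in\cS}\sigma(Q)\inf_Q(\cM_\sigma f)^2\Big)^{1/2}\Big(\sum_{Q\in\cS}\omega(Q)\inf_Q(\cM_\omega g)^2\Big)^{1/2}.
\end{equation*}
By \eqref{eq:sparsepack} and Lemma~\ref{lem:embed}, this is $\lesssim[\omega,\sigma]_{A_2}^{1/2}\Lambda$.

For the other sum put $A_I=\abs I\beta_I^2/\av{f\sigma}_I$ and $A_I'=\abs Ih_I^2/\av{g\omega}_I$. Then
\begin{align*}
 \sum_I\abs I\beta_Ih_I&=\sum_I\big(\av\sigma_I\av\omega_I\big)^{1/2}\big(A_I\av f_I^\sigma\big)^{1/2}\big(A_I'\av g_I^\omega\big)^{1/2}\\
 &\le[\omega,\sigma]_{A_2}^{1/2}\Big(\sum_IA_I\av f_I^\sigma\Big)^{1/2}\Big(\sum_IA_I'\av g_I^\omega\Big)^{1/2}.
\end{align*}
Proposition~\ref{prop:pack} and Lemma~\ref{lem:rh} give $\sum_{I\subset R}A_I\lesssim q\log q\int_R(\cM_\sigma f)\sigma$. Since $\av f_I^\sigma\le\inf_I\cM_\sigma f$, Lemma~\ref{lem:embed} yields
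\begin{equation*}
 \sum_IA_I\av f_I^\sigma\lesssim q\log q\int(\cM_\sigma f)^2\sigma\lesssim\Lambda\log\Lambda .
\end{equation*}
The sum with $A_I'$ is estimated in the same way.
\end{proof}

\section{Sharpness of the exponent}\label{sec:sharp}

All the lower bounds in Theorem~\ref{thm:sharp} come from one example.

\begin{proposition}\label{prop:example}
For every odd $N$ there is $f\ge0$ with $\norm f_1=1$, $\norm f_\infty=2^{3N}$ and $\norm{Wf}_1\gtrsim N^{3/2}$.
\end{proposition}

In \eqref{eq:paley} the digits of $n$ play two roles: they modulate $f$, and they select martingale differences. We shall cancel the modulation by means of later digits, so that the selection becomes free. It is then applied to the following function.

For $y\in\{0,1\}^N$ let $\maj(y)\in\{0,1\}$ be the digit that occurs more often, and let $\chi(y)=(-1)^{\maj(y)}$. For uniformly distributed $y$, the function $\chi$ has mean zero. Let $D_1,\dots,D_N$ be its martingale differences as $y_1,\dots,y_N$ are revealed in order, and put $Y=\sum_i\abs{D_i}$.

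\begin{lemma}\label{lem:maj}
One has $\mathbb EY\ge(N/3)^{1/2}$ and $\mathbb EY^2\le N$.
\end{lemma}

\begin{proof}
Let $Z=\sum_i(-1)^{y_i}$, so that $\chi=\operatorname{sign}Z$. By H\"older's inequality,
\begin{equation*}
 \mathbb EY\ge\sum_i\mathbb E(-1)^{y_i}D_i=\mathbb E\chi Z=\mathbb E\abs Z\ge\frac{(\mathbb EZ^2)^{3/2}}{(\mathbb EZ^4)^{1/2}}\ge(N/3)^{1/2}.
\end{equation*}
Moreover $\mathbb EY^2\le N\sum_i\mathbb ED_i^2=N$.
\end{proof}

We also use that for any real numbers $c_i$ there are $\epsilon_i\in\{0,1\}$ with
\begin{equation}\label{eq:select}
 \Big\lvert\sum_i\epsilon_ic_i\Big\rvert\ge\frac12\sum_i\abs{c_i}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
We group the first binary digits of a point, in this order, as
\begin{equation*}
 y^1,d_1,\ y^2,d_2,\ \dots,\ y^N,d_N,\ c,\ \zeta ,
\end{equation*}
where $y^t,c,\zeta\in\{0,1\}^N$ and $d_t\in\{0,1\}$. Let $f$ be $2^{3N}$ times the indicator of the set where
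\begin{equation*}
 d_1=\dots=d_N=0,\qquad c=y^1\oplus\dots\oplus y^N,\qquad\zeta_t=\maj(y^t)\quad(1\le t\le N).
\end{equation*}
This set has measure $2^{-3N}$.

Fix $t$, and let $J$ be an interval obtained by prescribing all digits before $y^t$, with $d_1=\dots=d_{t-1}=0$. Given $\epsilon\in\{0,1\}^N$, let $n$ be the integer whose digits are $\epsilon$ in each of the positions of $y^t,\dots,y^N,c$, one in the position of $\zeta_t$, and zero elsewhere. On the part of $J$ where $f\ne0$ we have
\begin{equation*}
 w_n=(-1)^{\epsilon\cdot(y^1\oplus\dots\oplus y^{t-1})}\chi(y^t)=\pm\chi(y^t),
\end{equation*}
with a sign that is constant on $J$.

Let $k$ be the position of the last digit of $y^t$. On $J$ we have $E_kf=2^{t-1}$, and hence $E_k(w_nf)=\pm2^{t-1}\chi(y^t)$. By \eqref{eq:paley},
\begin{equation*}
 2Wf\ge\abs{S_nf-S_{n^{(k)}}f}=2^{t-1}\Big\lvert\sum_i\epsilon_iD_i(y^t)\Big\rvert\qquad\text{on }J .
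\end{equation*}
As $\epsilon$ is arbitrary, \eqref{eq:select} gives $Wf\ge2^{t-3}Y(y^t)$ on $J$.

The sets $\{d_1=\dots=d_{t-1}=0,\ d_t=1\}$ are pairwise disjoint. The $t$-th one has measure $2^{-t}$ and is independent of $y^t$. Hence $\norm{Wf}_1\ge N\,\mathbb EY/8\gtrsim N^{3/2}$.
\end{proof}

To move between exponents we use Rubio de Francia's extrapolation in the form of \cite{Duo11}. Its use for lower bounds is taken from \cite{LPR15}. Let $\Phi_p(t)$ be the supremum of $\norm W_{L^p_\omega\to L^p_\omega}$ over $[\omega]_{A_p}\le t$.

\begin{lemma}\label{lem:extra}
Let $1<p<p_0<\infty$, $\omega\in A_p$ and $K\ge2\norm M_{L^p_\omega\to L^p_\omega}$. Then $\norm W_{L^p_\omega\to L^p_\omega}\le2\Phi_{p_0}(K^{p_0-p}[\omega]_{A_p})$.
\end{lemma}

\begin{proof}
For $f\ne0$ let $H=\sum_{j\ge0}K^{-j}M^j\abs f$. Then $H\ge\abs f$, $MH\le KH$ and $\norm H_{L^p_\omega}\le2\norm f_{L^p_\omega}$. Put $v=H^{p-p_0}\omega$. We have $\av v_I\le(K/\av H_I)^{p_0-p}\av\omega_I$, and by H\"older's inequality
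\begin{equation*}
 \av{v^{1-p_0'}}_I^{p_0-1}\le\av H_I^{p_0-p}\av{\omega^{1-p'}}_I^{p-1}.
\end{equation*}
Thus $[v]_{A_{p_0}}\le K^{p_0-p}[\omega]_{A_p}$. It remains to combine
\begin{equation*}
 \norm{Wf}_{L^p_\omega}\le\norm{Wf}_{L^{p_0}_v}\norm H_{L^p_\omega}^{1-p/p_0}\qquad\text{and}\qquad\norm f_{L^{p_0}_v}\le\norm H_{L^p_\omega}^{p/p_0}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Theorem~\ref{thm:main} with $\sigma=\omega^{-1}$ gives $\Phi_2(t)\lesssim t^{3/2}\log(2t)$. The dyadic maximal operator satisfies $\norm M_{L^p_\omega\to L^p_\omega}\le e\,p'[\omega]_{A_p}^{1/(p-1)}$, by the argument of \cite{Ler08}. So Lemma~\ref{lem:extra} with $p_0=2$ shows, for $1<p\le2$ and with an absolute constant,
\begin{equation*}
 \norm W_{L^p_\omega\to L^p_\omega}\lesssim\Theta^{3/2}\log\Theta,\qquad\Theta=p'[\omega]_{A_p}^{1/(p-1)}.
\end{equation*}
This contains the upper bounds in (a) and (b). By Yano's theorem \cite{Yan51}, a sublinear operator on $[0,1)$ with $L^p$ norm $O((p')^a)$ as $p\to1$ maps $L(\log L)^a$ to $L^1$. This gives the positive part of (c).

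The function $f$ of Proposition~\ref{prop:example} satisfies $\norm f_p\le2^{3N/p'}$ and $\norm f_{L(\log L)^a}\lesssim N^a$ for $a\ge0$. The second bound gives the negative part of (c). The first, with $N$ comparable to $p'$, gives the lower bound in (b).

Finally, let $t$ be large and define $r\in(1,p)$ by $(2r')^{p-1}=t$. Since $\norm M_{L^r\to L^r}\le r'$, Lemma~\ref{lem:extra} for the exponents $r<p$ and the weight $1$ gives
\begin{equation*}
 2\Phi_p(t)\ge\norm W_{L^r\to L^r}\gtrsim(r')^{3/2}\gtrsim t^{\frac3{2(p-1)}}.
\end{equation*}
For bounded $t$ it suffices that $\Phi_p(t)\ge1$.
\end{proof}

\section{Everywhere divergent series}\label{sec:div}

In the previous example each point profits from a single block $y^t$. For divergence we need one frequency that profits from all blocks. The obstacle is that a product of $N$ majority functions has conditional mean zero until the last block is reached. We therefore give each block an address, and let a frequency read the block only when the address has a prescribed value.

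\begin{proposition}\label{prop:poly}
For every odd $N\ge3$ there are an integer $K\ge N^2$, a function $P\ge0$ that is constant on the intervals of $\cD_K$, and a number $\lambda\gtrsim N^{3/2}$ with the following properties. One has $\norm P_1\lesssim1$ and $\norm P_\infty\le2^{5N^2}$, and for every $x$ there are $n'\le n\le2^K$ with
\begin{equation*}
 \abs{S_nP(x)-S_{n'}P(x)}\ge\lambda .
\end{equation*}
\end{proposition}

\begin{proof}
Choose $\mu$ with $N\le2^\mu<2N$, and put $\ell=N(N+\mu)$ and $K=2\ell+N2^\mu$. We group the first $K$ digits of a point as $v,c,\zeta$. Here
\begin{equation*}
 v=(u^1,y^1,\dots,u^N,y^N),\qquad u^t\in\{0,1\}^\mu,\quad y^t\in\{0,1\}^N,
\end{equation*}
the string $c$ has $\ell$ digits, and $\zeta$ has one digit $\zeta_{t,\alpha}$ for each $1\le t\le N$ and $\alpha\in\{0,1\}^\mu$. Let $f$ be $2^{K-\ell}$ times the indicator of the set where
\begin{equation*}
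 c=v,\qquad\zeta_{t,\alpha}=\begin{cases}\maj(y^t)&\text{if }\alpha=u^t,\\0&\text{otherwise.}\end{cases}
\end{equation*}
Then $E_\ell f=1$ and $f\le2^{4N^2}$.

Fix a point $x$, and let $\alpha^t=u^t(x)$ be its addresses. Given $\epsilon\in\{0,1\}^\ell$, let $n$ have the digits $\epsilon$ in the positions of both $v$ and $c$, ones in the positions of $\zeta_{1,\alpha^1},\dots,\zeta_{N,\alpha^N}$, and zeros elsewhere. Where $f\ne0$, the two copies of $\epsilon$ cancel in $w_n$. Consequently
\begin{equation*}
 E_\ell(w_nf)=\prod_{t=1}^N\psi_t,\qquad\psi_t=\begin{cases}\chi(y^t)&\text{if }u^t=\alpha^t,\\1&\text{otherwise,}\end{cases}
\end{equation*}
and this function does not depend on $\epsilon$. The factors $\psi_t$ are independent, have modulus one, and have mean $1-2^{-\mu}$. So if $k$ is the position of the $i$-th digit of $y^t$, then
\begin{equation*}
 \abs{\Delta_k(w_nf)(x)}=(1-2^{-\mu})^{N-t}\abs{D_i(y^t(x))}\ge e^{-1}\abs{D_i(y^t(x))}.
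\end{equation*}
By \eqref{eq:paley} and \eqref{eq:select} we can choose $\epsilon$ so that, with $n'=n^{(\ell)}$,
\begin{equation}\label{eq:osc}
 \abs{S_nf(x)-S_{n'}f(x)}\ge\frac1{2e}\sum_{t=1}^NY(y^t(x)).
\end{equation}

Let $\lambda=N\,\mathbb EY/(4e)$, and let $E$ be the set where $\sum_tY(y^t)<N\,\mathbb EY/2$. The variables $Y(y^t)$ are independent and nonnegative. We use $e^{-u}\le1-u+u^2/2$ for $u\ge0$, together with Lemma~\ref{lem:maj}. Markov's inequality for $\exp(-\xi\sum_tY(y^t))$, with $\xi=\mathbb EY/(2N)$, then gives
\begin{equation*}
 \abs E\le\exp\big(-(\mathbb EY)^2/8\big)\le e^{-N/24}.
\end{equation*}
Put $P=f+\lambda\one_E$. Since $\lambda\le N^{3/2}$, the norm bounds hold. For $x\in E$ take $n=2^K$ and $n'=0$, which gives $S_nP(x)-S_{n'}P(x)=P(x)\ge\lambda$. For $x\notin E$ use \eqref{eq:osc}. The term $\lambda\one_E$ does not contribute there, because its Walsh coefficients vanish from $2^\ell$ on and $n'\ge2^\ell$.
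\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $P_j,K_j,\lambda_j$ be given by Proposition~\ref{prop:poly} for an odd number $N_j$, and put $H_j=2^jj\lambda_j^{-1}P_j$. For fixed $j$ and $N_j\to\infty$ we have
\begin{equation*}
 \norm{H_j}_1=O(N_j^{-3/2}),\qquad\sup_{1\le t\le\norm{H_j}_\infty}\frac{\varphi(t)}t=o(N_j^{3/2}),
\end{equation*}
the latter because $\log\norm{H_j}_\infty=O(N_j^2)$. So we can choose the $N_j$ successively such that $K_j$ is strictly increasing and
\begin{equation*}
 \norm{H_j}_1\le2^{-j},\qquad\int_{\{H_j>1\}}\varphi(H_j)\le2^{-j}.
\end{equation*}

Let $f=\sum_{j\ge1}2^{-j}r_{K_j+1}H_j\in L^1$. Almost everywhere $H_j\to0$, and hence $\abs f\le\max_jH_j$. Therefore $\int\varphi(\abs f)\le\varphi(1)+1$.

The Walsh coefficients of the $j$-th term are supported in $[2^{K_j},2^{K_j+1})$, and these ranges are disjoint. So for $n'\le n\le2^{K_j}$,
\begin{equation*}
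 S_{2^{K_j}+n}f-S_{2^{K_j}+n'}f=j\lambda_j^{-1}r_{K_j+1}(S_nP_j-S_{n'}P_j).
\end{equation*}
Thus $\sup_n\abs{S_nf(x)}\ge j/2$ for all $x$ and all $j$.
\end{proof}

\begin{remark}\label{rem:sparse}
Suppose that \eqref{eq:sparse} holds with a constant $C(s)$ in place of $s'$. Take $P$ from Proposition~\ref{prop:poly} with $N^2$ comparable to $s'$, so that $\norm P_s\lesssim1$. Let $g$ be the indicator of the set $\{M(P^s)\le2\norm P_s^s\}$, which has measure at least $\frac12$. Only intervals meeting this set contribute to the sparse form, which is therefore $\lesssim\sum_{Q\in\cS}\abs Q\le2$. The left hand side is at least $\lambda/4$. Hence $C(s)\gtrsim(s')^{3/4}$.
\end{remark}

\end{document}
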